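\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ind}{ind}

\title[The sharp upper bound for the Froude number]{The sharp upper bound for the Froude number of irrotational solitary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How fast can a solitary gravity wave travel? Computations going back to Longuet-Higgins and Fenton show that, along the family of waves issuing from still water, the Froude number rises to a first maximum of about $1.294$ before the highest wave is reached. We prove that this first maximum is the sharp bound. All regular solitary waves lie on one analytic curve, its first turning point is nondegenerate, and no solitary wave, regular or extreme, is faster. We also prove that every wave beyond this turning point is linearly unstable. The main step is to write the water wave problem as an obstacle problem in the plane of velocities, where an explicit barrier determines the direction in which the curve turns.
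\end{abstract}

\maketitle

\section{Introduction}

The speed of a solitary wave has been a central question since Russell's observations. We consider two-dimensional irrotational gravity waves, in units for which gravity and the relative mass flux equal one. In a frame moving with the wave, the stream function $\psi$ and the surface profile $\eta$ satisfy
\begin{equation}\label{eq:problem}
\begin{aligned}
\Delta\psi&=0&&\text{in }0<y<\eta(x),\\
\psi=1,\quad \tfrac12|\nabla\psi|^2+y&=r&&\text{on }y=\eta(x),\\
\psi&=0&&\text{on }y=0.
\end{aligned}
\end{equation}
A solitary wave is a solution with non-constant $\eta$ such that $\eta\to1/c$ and $\nabla\psi\to(0,c)$ as $x\to\pm\infty$. Its Bernoulli constant and Froude number are
\[
r=\frac{c^2}{2}+\frac1c,\qquad \Fr=c^{3/2}.
\]
We write $a$ for the value of $|\nabla\psi|$ at the crest. The wave is \emph{regular} if $a>0$ and \emph{extreme} if $a=0$.

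The lower bound $\Fr>1$ is sharp; see \cite{AT,KLW}. From above, Starr \cite{Starr} obtained $\Fr<\sqrt2$, and Lokharu and Weber \cite{LW} recently improved this to $\Fr<1.3451$. The expected bound is the value $1.294$ found numerically in \cite{LHF}, at the first turning point of the branch of waves issuing from still water. Two things separate such a computation from a theorem, however accurate it is. There might be waves off this branch, as pointed out in \cite{LW}. Moreover, the branch contains infinitely many degenerate points \cite{Plotnikov}, so the speed might exceed its first maximum later on. We exclude both possibilities.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] Up to translation, there is exactly one solitary wave for each $a\in(0,1)$, and there are no other regular solitary waves. The wave and its Froude number $\Fr(a)$ depend analytically on $a$, and $\Fr(a)\to1$ as $a\to1$.
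\item[(ii)] There is $a_*\in(0,1)$ such that $\Fr'<0$ on $(a_*,1)$, $\Fr'(a_*)=0$, $\Fr''(a_*)<0$, and
\[
\Fr(a)<\Fr(a_*)\qquad\text{for all }a\ne a_*.
\]
\item[(iii)] Every extreme solitary wave has $\Fr\le\Fr(a_*)$.
\end{enumerate}
In particular, a solitary wave with Froude number $\Fr$ exists if and only if $1<\Fr\le\Fr(a_*)$.
\end{theorem}

The same argument controls the Morse index, and through it the dynamics.

\begin{theorem}\label{thm:unstable}
Every solitary wave with $0<a<a_*$ has Morse index at least two. The water wave equations linearized at such a wave have a nonzero solution proportional to $e^{\sigma t}$, with $\sigma>0$, whose surface data belong to $H^k(\R)$ for every $k$.
\end{theorem}

A few remarks are in order.
\begin{itemize}
\item Theorem \ref{thm:main} identifies the optimal constant as the quantity computed in \cite{LHF}. The proof uses no numerics, and it does not certify the decimal value $1.294$.
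\item Lin \cite{Lin} assumed that the branch has no secondary bifurcation, and he obtained instability on infinitely many parameter intervals beyond the first turning point. Part (i) verifies his assumption. Theorem \ref{thm:unstable} covers the whole of the branch beyond that point, as suggested by the computations in \cite{Tanaka,LHT}. For deep-water Stokes waves close to the extreme one, uniqueness and instability were recently obtained by Li and Yang \cite{LY}.
\item We do not determine the order of the later extrema of $\Fr$, nor do we prove stability of any wave.
\end{itemize}

The earlier bounds come from inequalities for a single wave. We study instead the direction of the folds of the solution curve. In Section \ref{sec:nodal} we count intersections of two flows below the crest. If the speed ever returned to its first maximum, this count would force a local minimum of the speed at which the linearized solution has only one node below the crest. Section \ref{sec:hodograph} shows that every fold with one node is a strict maximum. The two theorems are then proved in Sections \ref{sec:proof} and \ref{sec:unstable}.

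The transformation in Section \ref{sec:hodograph} is of Baiocchi type. Brezis and Stampacchia \cite{BS} used such a transformation in the hodograph plane for flow past a profile. Nodal arcs of a linearized solution, and the conjugate function of its quotient by $\psi_x$, were used by Lokharu \cite{Lokharu} to prove that extreme Stokes waves are convex.

\section{Preliminaries}\label{sec:prelim}

Put $u=\psi_y$, $v=\psi_x$ and $\omega=u+iv=qe^{i\theta}$, so that the relative velocity is $(u,-v)$. We use the following known properties of regular solitary waves.
\begin{itemize}
\item We have $c>1$ and $u>0$. After a translation, $\psi$ is even in $x$, with $\eta'<0$ for $x>0$ and $v>0$ for $x,y>0$ \cite{CS,KLW}. The flow is analytic up to the boundary and tends exponentially to its limit \cite{AT,CS}.
\item If $c_+<1$ is the other positive root of $t^2/2+1/t=r$, then $\eta(0)>1/c_+$ \cite{KN,KK}. Equivalently, $a<c_+$.
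\item We have $r<4^{1/3}$ \cite{Starr} and $|\eta'|<1$ \cite{Amick}.
\item A solitary wave exists for every $a\in(0,1)$ \cite{AT}. (Nekrasov's parameter in \cite{AT} equals $6/(\pi a^3)$.)
\end{itemize}
As usual, an extreme wave is understood to have continuous $\omega$ and to have the properties in the first item away from its crest. Since $r$ is an increasing function of $\Fr$ with positive derivative, we work with $r$ throughout.

The pressure $p=r-y-q^2/2$ is superharmonic. It vanishes on the surface, satisfies $p_y=-1$ on the bed, and is nonnegative at infinity. Hence $p>0$ below the surface, and its outward normal derivative $p_n$ is negative on the surface. The horizontal acceleration $-p_x$ is therefore positive on the right half of the surface, so both $u$ and $q$ increase there from $a$ to $c$. Let $b=u(0,0)$. Hopf's lemma for $v$ shows that $u$ increases from $a$ to $b$ down the crest line, and from $b$ to $c$ along the bed. In particular $b\ge1/\eta(0)>1/2$.

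Let $\zeta=\varphi+i\psi$ be the complex potential. It ranges over the strip $\cS=\{0<\psi<1\}$, with the crest at $\zeta=i$. The function $Z=x+i(y-r)$ satisfies $Z_\zeta=1/\omega$, and Bernoulli's condition is $q^2/2+\im Z=0$. For a variation $\dot Z$ of the wave at fixed $\zeta$, put $w=\im(\omega\dot Z)$. Linearization gives Plotnikov's problem \cite{Plotnikov}
\begin{equation}\label{eq:lin}
\Delta w=0\ \text{ in }\cS,\qquad w_\psi=\beta w\ \text{ on }\psi=1,\qquad w=-\delta u\ \text{ on }\psi=0,
\end{equation}
where $\delta=\dot r$ and
\[
\beta=\frac{u}{q^4}-\theta_\varphi=-\frac{p_n}{q^3}>0 .
\]
The function $v$ solves \eqref{eq:lin} with $\delta=0$, and $\beta\to c^{-3}<1$ exponentially.

We recall the standard asymptotics in a strip \cite{KM}. A bounded solution of \eqref{eq:lin} tends to $-\delta c\,(1+\psi/(c^3-1))$. If $\delta=0$, then as $\varphi\to+\infty$ it equals
\begin{equation}\label{eq:asymp}
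Ce^{-\kappa\varphi}\sin\kappa\psi,\qquad \tan\kappa=c^3\kappa,\quad 0<\kappa<\pi/2,
\end{equation}
up to terms that decay exponentially faster, together with their derivatives. We have $C>0$ if the solution is positive. The same is true for any other coefficient that tends exponentially to $c^{-3}$. In particular, the quotient of two such solutions has a limit at infinity if the denominator is positive.

For $f\in H^1(\cS)$ vanishing on the bed, put
\[
Q(f)=\iint_{\cS}|\nabla f|^2-\int_{\psi=1}\beta f^2 .
\]
On harmonic functions this is the form of $\cA-\beta$, where $\cA$ is the Fourier multiplier $k\coth k$. The essential spectrum of $\cA-\beta$ is $[1-c^{-3},\infty)$. The \emph{Morse index} $\ind$ of the wave is the number of negative eigenvalues with even eigenfunctions. For odd $f$ we have $Q(f)=\iint v^2|\nabla(f/v)|^2$. Thus
\begin{equation}\label{eq:odd}
Q(f)\ge0\ \text{ for odd }f,\ \text{ with equality only for multiples of }v .
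\end{equation}

\section{Intersections below the crest}\label{sec:nodal}

Let $h(x,\psi)=y-r$ be the height of the streamlines. It satisfies
\[
(1+h_x^2)h_{\psi\psi}-2h_xh_\psi h_{x\psi}+h_\psi^2h_{xx}=0,\qquad
\frac{1+h_x^2}{2h_\psi^2}+h=0\ \text{ on }\psi=1,
\]
and $h=-r$ on $\psi=0$. For $x>0$, the function $(h+r)/\psi$ decreases strictly in $x$, also on $\psi=0$, and $h$ tends to $h^\infty=\psi/c-r$. The difference of two solutions satisfies a linear elliptic equation without zeroth-order term, and a homogeneous oblique condition on $\psi=1$. So does $w/u$, which is the variation of $h$.

\begin{lemma}\label{lem:nodal}
Let $H=h_2-h_1$ for two different solitary waves, at most one of which is extreme. Alternatively, let $H=w/u$ for a nonzero bounded even solution of \eqref{eq:lin}. Then $H(0,1)\neq0$, and all zeros of $H(0,\cdot)$ in $[0,1)$ are simple.
\end{lemma}

\begin{proof}
In the first case put $\delta=r_2-r_1$. In both cases $H=-\delta$ on the bed. The limit of $H$ at infinity has the sign of $-\delta$ on $[0,1]$, and it vanishes if $\delta=0$.

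We first show that \emph{every component $\cN$ of $\{H\ne0\}$ in $[0,\infty)\times[0,1]$ meets the line $x=0$}. Suppose that $\cN$ does not. If $\delta\ne0$, then $\overline\cN$ is compact and disjoint from the bed. If one wave is extreme, then $H(0,1)\neq0$, so $\overline\cN$ does not contain the crest.

In the linear case, the odd extension of $w1_{\cN}$ has $Q=0$. By \eqref{eq:odd} and analyticity, $w$ is a multiple of $v$. This is impossible, as $w$ is even.

In the nonlinear case we use the sliding method \cite{BN}. We may assume that $H>0$ in $\cN$. Then $h_1>h_2^\infty$ on $\overline\cN\cap\{\psi>0\}$. This is clear if $\delta=0$. If $\delta\ne0$, it holds on the relative boundary of $\cN$, where $h_1=h_2$. It also holds on each surface interval in $\cN$, since $h_1$ is decreasing and equals $h_2$ at the right endpoint. The maximum principle extends it to $\cN$.

Put $H_t=h_2(x+t,\psi)-h_1(x,\psi)$ and $K=\overline\cN\cap\{x\le X\}$. For large $X$ and all $t\ge0$, the inequality $H_t\le0$ on $K$ implies $H_t\le0$ on $\cN$. Indeed, if $\delta\ne0$ we can arrange $K=\overline\cN$. If $\delta=0$, the problem for $H_t$ tends, uniformly in $t$ as $x\to\infty$, to $H_{xx}+c^2H_{\psi\psi}=0$ with $c^3H_\psi=H$ on $\psi=1$. For small $\varepsilon$ it then has the positive strict supersolution $\varepsilon+\psi-\varepsilon\psi^2$ in $x\ge X$.

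Now $\max_KH_t/\psi$ is positive for $t=0$ and negative for large $t$. Hence it vanishes for some $t>0$, and then $H_t\le0$ in $\cN$. At a maximum point we have $H/\psi>H_t/\psi=0$, so all nearby points with $\psi>0$ belong to $\cN$. The strong maximum principle and Hopf's lemma give $H_t\equiv0$ near that point, and hence everywhere. This is impossible because $h_2(\cdot+t,\psi)$ is not even.

Suppose finally that the lemma fails at a point $A=(0,\psi_0)$. After rescaling $x$, the leading Taylor polynomial of $H$ at $A$ is harmonic and even in $x$. Its degree is at least two if $0<\psi_0<1$. If $\psi_0=1$, it satisfies the Neumann condition and has positive even degree. If $\psi_0=0$, it vanishes on the bed and has degree at least three. In each case there is a short segment from $A$ into $x>0$ on which $H$ has one sign, say $H>0$, with the following property: between this segment and each vertical direction pointing into the strip, there are points arbitrarily close to $A$ where $H<0$. Continue the segment within its component until it first meets $x=0$. This path and its mirror image bound a region. We have $H\ge0$ on its boundary and $H<0$ somewhere inside, which contradicts the maximum principle.
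\end{proof}

\begin{proposition}\label{prop:curve}
Part {\rm(i)} of Theorem \ref{thm:main} holds. Moreover, $\cA-\beta$ has an even kernel if and only if $\dd r/\dd a=0$, and this kernel is then one-dimensional.
\end{proposition}

\begin{proof}
Since $h(0,1)=-a^2/2$, uniqueness follows from Lemma \ref{lem:nodal}. Write $e(\varphi)=y(\varphi,1)-1/c$. The wave with crest speed $a$ solves
\[
(c^2-2e)\bigl((c^{-1}+\cA e)^2+e'^2\bigr)=1,\qquad c^2-2e(0)=a^2 .
\]
This is an analytic equation for $(e,c)\in H^2\times\R$ with values in $H^1\times\R$; we use even functions and a small exponential weight. The derivative of the first equation in $e$ is elliptic of order one, because $c^{-1}+\cA e=x_\varphi>0$. It is homotopic through such operators to its limit at infinity, which is a multiple of the invertible operator $\cA-c^{-3}$. The full derivative is therefore Fredholm of index zero. An element of its kernel gives a bounded even solution of \eqref{eq:lin} with $w(i)=0$. By Lemma \ref{lem:nodal} we have $w=0$, and so the element vanishes. The implicit function theorem gives analyticity.

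By the same lemma, the bounded even solutions of \eqref{eq:lin}, with $\delta$ free, form a one-dimensional space. It is spanned by the derivative along the curve, which proves the last assertion. Finally, $a<c_+<1$ shows that $c_+\to1$, $r\to3/2$ and $c\to1$ as $a\to1$.
\end{proof}

From now on the curve is parametrized by $s=-a\in(-1,0)$. A dot denotes $\dd/\dd s$, and $w=\im(\omega\dot Z)$. For $s_1\le s_2$, let $N(s_1,s_2)$ be the number of zeros in $(0,1)$ of
\[
H_{s_1,s_2}(\psi)=\frac{h_{s_2}(0,\psi)-h_{s_1}(0,\psi)}{s_2-s_1},
\]
where the quotient means $w/u$ if $s_1=s_2$. This function depends continuously on $(s_1,s_2)$ in $C^1[0,1]$. Let $\mathcal Z$ be the set where $H_{s_1,s_2}(0)=0$. It consists of the pairs $s_1<s_2$ with $r(s_1)=r(s_2)$, and of the pairs $(s,s)$ with $\dot r(s)=0$.

\begin{corollary}\label{cor:count}
The number $N$ is locally constant on $\mathcal Z$ and on its complement. If $s_1$ is the smallest parameter with $r(s_1)=r(s_2)$, then $N(s_1,s_2)\le1$.
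\end{corollary}

\begin{proof}
The first claim follows from Lemma \ref{lem:nodal}. For the second, note that $r(s)<r(s_2)$ for $s<s_1$, so $N(s,s_2)$ is constant for these $s$. As $s\to-1$, the bounds $a\le u\le c$ show that $h_s(0,\psi)\to\psi-3/2$ in $C^1$. The function $h_{s_2}(0,\psi)-\psi+3/2$ is strictly convex, negative at $0$ and positive at $1$. It has exactly one zero, which is simple, and hence $N(s,s_2)=1$. Since simple interior zeros persist under perturbation, $N(s_1,s_2)\le1$.
\end{proof}

We call $s$ a \emph{fold with one node} if $\dot r(s)=0$ and $N(s,s)\le1$.

\section{Estimates in the hodograph plane}\label{sec:hodograph}

The aim of this section is the following result.

\begin{proposition}\label{prop:fold}
At a fold with one node, $\int_{\psi=1}\dot\beta w^2>0$ and $\ddot r<0$.
\end{proposition}

By the monotonicity properties in Section \ref{sec:prelim} and the argument principle, $\omega$ maps the right half of $\cS$ conformally onto a domain $D_+$ in $\{v>0\}$. Its boundary consists of three parts:
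\begin{itemize}
\item the image $[a,b]$ of the crest line;
\item the image $[b,c)$ of the bed;
\item the image $\Gamma$ of the surface, which is a graph over $(a,c)$.
\end{itemize}
The whole strip is mapped onto a symmetric domain $D$, slit along $[b,c)$. We have $\omega_\zeta\ne0$ on $\overline\cS\setminus\{0\}$ and $\omega_{\zeta\zeta}(0)>0$. At $\zeta=i$ and $\zeta=0$ this holds because $v$ is positive in a quadrant, which forces its leading Taylor polynomial to be quadratic. We orient $\Gamma$ from $a$ to $c$, with unit tangent $\mathbf t$ and outward normal $n$. Complex numbers are identified with vectors.

We regard $\zeta$, $Z$ and $p$ as functions of $\omega$. For holomorphic $F$ put
\[
\cP F=\re F+v\im F',\qquad L=\partial_u^2+\partial_v^2-\frac2v\,\partial_v .
\]
Direct differentiation gives, for $\Xi=\cP F$,
\begin{equation}\label{eq:conj}
L\Xi=0,\qquad \dd\Xi=v^2(\rho_u\,\dd v-\rho_v\,\dd u),\qquad \rho=\frac{\re F'}{v}.
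\end{equation}
We also need the inversion $\tilde\omega=-1/\xi$, where $\xi=\omega-a$. Its imaginary part is $\tilde v=v/|\xi|^2$. If $\cP$ is applied to $F/\xi^2$ in the variable $\tilde\omega$, the result is $\tilde\Xi=\Xi/|\xi|^2$. Hence \eqref{eq:conj} becomes
\begin{equation}\label{eq:conjinv}
\dd\tilde\Xi=\tilde v^2(\tilde\rho_v\,\dd u-\tilde\rho_u\,\dd v),\qquad
\tilde\rho=\frac{W_F}{\tilde v},\qquad W_F=\re\Bigl(\frac{2F}{\xi}-F'\Bigr).
\end{equation}

Define $G_0$ and $U$ by
\[
G_0'=i(\zeta-i)-i\omega Z,\qquad G_0(a)=-\frac{a^4}8,\qquad U=\cP G_0+\frac{q^4}8 .
\]
The next lemma says that $U$ solves an obstacle problem with free boundary $\Gamma$.

\begin{lemma}\label{lem:U}
We have $U_u=1-\psi-up$, $U_v=-vp$ and $LU=q^2$. On $\Gamma$,
\[
U=0,\qquad \nabla U=0,\qquad \nabla^2U=q^2\,n\otimes n .
\]
Moreover, $U>0$ in $D_+$ and on $(a,c)$. The restriction of $U$ to $[a,c]$ is $C^1$, and it satisfies $U'\le u^3/3$ and $U\le u^4/12$. On $[b,c]$,
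\begin{equation}\label{eq:slit}
U'=1-ru+\tfrac12u^3=\tfrac12(u-c)(u-c_+)(u+c+c_+),\qquad U(c)=0.
\end{equation}
\end{lemma}

\begin{proof}
The formulas for $\nabla U$ follow from $G_0''=-iZ$, and $L(q^4/8)=q^2$. Thus $\nabla U=0$ on $\Gamma$. Together with $U(a)=0$, this gives the other boundary values. Positivity follows from $U_v=-vp$, and \eqref{eq:slit} follows from $\psi=y=0$ on the bed. Both on $(a,b)$, where $\dd\psi=u\,\dd y$, and on $(b,c)$, we find $U''=u^2-p\le u^2$. Integration from $a$ gives the upper bounds.
\end{proof}

For the rest of the section we fix a fold with one node. Let $G$ and $\Sigma=\cP G$ be the derivatives of $G_0$ and $U$ in $s$ at fixed $\omega$. Then $G'=-i\omega\dot Z$, where $\dot Z$ is taken at fixed $\zeta$. Hence $\re G'=w$. Since $\dot c=0$, the function $G'$ is bounded, and $\Sigma$ is continuous on $\overline{D_+}$. Let $V=\dot\omega\cdot n$ be the normal velocity of $\Gamma$. Differentiation of the boundary conditions and of \eqref{eq:slit} gives
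\begin{equation}\label{eq:Sigma}
\Sigma=0\ \text{ on }\Gamma\cup[b,c],\qquad \Sigma_n=-q^2V\ \text{ on }\Gamma,\qquad \Sigma_u(a)=a^2 .
\end{equation}

\begin{lemma}\label{lem:signs}
We have $V>0$ on $\Gamma$, $w_\psi<0$ on the bed for $\varphi\ne0$, and $\dot b\ge0$. The function $W_G$ is positive in $D$ and on $\Gamma$, and it vanishes on the slit.
\end{lemma}

\begin{proof}
On $(a,b)$, the derivative $\Sigma_u=w$ has at most one zero and is positive near $a$. Since $\Sigma(a)=\Sigma(b)=0$, we get $\Sigma>0$ on $(a,b)$, and $w$ does change sign. The maximum principle and Hopf's lemma give $\Sigma>0$ in $D_+$ and $V>0$.

By \eqref{eq:conj}, the quotient $\rho=w/v$ decreases along $\Gamma$ to a limit $\rho_\infty$. This limit is negative, since otherwise $w\ge0$ on the boundary of $\cS$ and hence everywhere. On the slit, \eqref{eq:conj} and $\Sigma\ge0$ give $\rho_u\ge0$. By \eqref{eq:asymp}, the limit of $\rho$ along the slit is also $\rho_\infty$. Hence $w_\psi=\rho v_\psi<0$ on the bed for $\varphi\neq0$. From $\dot\omega=-\omega^2\dot Z_\zeta$ we obtain $\dot b=-b\,w_\psi(0)\ge0$.

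By \eqref{eq:conjinv}, the quotient $W_G/\tilde v$ increases along $\Gamma$, and it starts from zero. So $W_G>0$ on $\Gamma$, and also $W_G(a)=a^2$. On the slit $\re G=0$, so $W_G=0$ there. Since $W_G$ is bounded and harmonic, it is positive in $D$.
\end{proof}

We now construct a barrier for $\Sigma$. Fix a point $\omega_0=u_0+iv_0\in\Gamma$, and put
\[
\Pi(u)=\int_{u_0}^u(u-t)(\lambda t^2-2t)\,\dd t,
\]
where $\lambda$ is chosen so that $\Pi(a)=0$. Then $2/\lambda$ is a weighted mean of $t$ over $(a,u_0)$, so $a<2/\lambda<u_0$. The polynomial $\Pi$ is concave on $[a,2/\lambda]$, is convex on $[2/\lambda,\infty)$, and has a double zero at $u_0$. Therefore $\Pi\ge0$ on $[a,\infty)$ and $\Pi'(a)>0$. Define
\[
\Theta=(b-u)U_u-vU_v+(4-\lambda b)U+b\,\Pi(u).
\]

\begin{lemma}\label{lem:barrier}
We have $L\Theta=-\lambda bv^2$ in $D_+$, $\Theta\ge0$ on $\Gamma\cup[b,c]$, and $\Theta(b)>0$.
\end{lemma}

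\begin{proof}
The first claim follows from $LU_u=2u$, $L(\omega\cdot\nabla U)=4q^2$ and $\Pi''=\lambda u^2-2u$. On $\Gamma$ we have $\Theta=b\Pi\ge0$. It remains to consider $u\in[b,c]$, where
\[
\Theta=-(u-b)U'+(4-\lambda b)U+b\Pi .
\]
Write $\Pi=\lambda u^4/12-u^3/3+\ell(u)$ with $\ell$ affine. Since $\lambda a<2$,
\[
\ell(a)=\tfrac1{12}a^3(4-\lambda a)>0,\qquad \ell'=\Pi'(a)+\tfrac13a^2(3-\lambda a)>0 .
\]
If $\lambda b\ge4$, the bounds $U'\le u^3/3$ and $U\le u^4/12$ give $\Theta\ge b\,\ell(u)>0$.

Let $\lambda b<4$, and put $\gamma=\max(\lambda b-3,0)<1$. Then
\[
\Theta\ge(1-\gamma)\bigl[U-(u-b)U'\bigr]+\bigl[b\Pi-\gamma(u-b)U'\bigr].
\]
By \eqref{eq:slit}, on the slit $U$ is concave for $u\le c_+$ and nonincreasing for $u\ge c_+$. Hence the first bracket is nonnegative, and it is positive at $u=b$. For the same reason, $U'\le b^3/3$ on the slit. The second bracket is clearly nonnegative if $\gamma=0$. If $\gamma>0$, then $\Pi$ is convex on $[b,\infty)$ and $\Pi'(b)\ge\gamma b^2/3$. Thus $b\Pi\ge\gamma(u-b)b^3/3$, and the second bracket is again nonnegative.
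\end{proof}

The next lemma is the main estimate. It says that $\Gamma$ advances more slowly than it would under the dilation about $b$ that gives the point $a$ the same velocity.

\begin{lemma}\label{lem:V}
Everywhere on $\Gamma$,
\[
V<\frac{(\omega-b)\cdot n}{b-a}.
\]
\end{lemma}

\begin{proof}
Fix $\omega_0\in\Gamma$ and the corresponding barrier $\Theta$. Put
\[
m=\frac{\Theta_u(a)}{\Sigma_u(a)}=b-a+\frac{b\,\Pi'(a)}{a^2}>b-a,\qquad
\Xi=\Theta+\tfrac14\lambda bv^4-m\Sigma .
\]
We shall prove that $\Xi>0$ on $(a,b)$. This suffices. Indeed, $\Theta-m\Sigma$ is then a continuous supersolution for $L$ which is nonnegative on $\partial D_+$, and hence in $D_+$. It vanishes at $\omega_0$. Taking the normal derivative there, and using Lemma \ref{lem:U}, \eqref{eq:Sigma} and $\Pi'(u_0)=0$, we get $mV\le(\omega_0-b)\cdot n$. The lemma follows because $V>0$.

We have $L\Xi=0$, and $\Xi=\cP F$ with
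\[
F=(b-\omega)G_0'+(4-\lambda b)G_0-mG+\text{a real polynomial}.
\]
To see this, note that $\partial_u\cP F=\cP(F')$ and $\omega\cdot\nabla\cP F=\cP(\omega F')$. Also, a polynomial solution of $L\Xi=0$ that is even in $v$ is determined by its values on $v=0$. By the choice of $m$, the function $F$ has at least a double zero at $a$, so $W_F=O(|\xi|)$. Since $\zeta-\omega Z$ is bounded and $v$ decays exponentially, $W_F$ and its gradient with respect to $\zeta$ are bounded in $\cS$.

Suppose that $\Xi$ is not positive on $(a,b)$, and let $u_1$ be its largest zero there. Let $\Lambda$ be the path that follows $\Gamma$ from $a$ to $c$ and then the real axis from $c$ back to $u_1$. By Lemma \ref{lem:barrier}, $\Xi\ge0$ on $\Lambda$ and $\Xi>0$ on $(u_1,b]$. We construct a test function that contradicts this.

\emph{Step 1: a Green function.} By \eqref{eq:conjinv} and \eqref{eq:Sigma}, $W_G$ satisfies the surface condition
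\[
W_\psi=\tilde\beta W,\qquad \tilde\beta=\partial_\psi\log\tilde v=\beta+2\partial_\varphi\arg\xi .
\]
The coefficient $\tilde\beta$ is smooth, also at the crest, and tends exponentially to $c^{-3}$. Let $\tilde Q$ be the form $Q$ with $\tilde\beta$ in place of $\beta$. Since $W_G>0$, we have $\tilde Q(f)=\iint W_G^2|\nabla(f/W_G)|^2$. Hence $\tilde Q(f)>0$ for every nonzero $f$ that also vanishes on the segment $[0,i\psi_1]\subset\overline\cS$ corresponding to $[u_1,b]$.

The strip cut along this segment is mapped conformally onto $\cS$ by
\[
\cosh\frac{\pi\zeta'}2=\frac{\cosh(\pi\zeta/2)}{\cos(\pi\psi_1/2)} .
\]
This turns $\tilde\beta$ into a smooth even coefficient $\beta_1$, which again tends exponentially to $c^{-3}$. The operator $\cA-\beta_1$ has positive essential spectrum and a positive form, so it is invertible. Its inverse preserves positivity, because the form does not increase under $f\mapsto|f|$. Apply the inverse to the Dirac mass at the crest, and extend the result harmonically.

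We obtain a positive harmonic function $W_1$ in $D\setminus[u_1,b]$. It is even in $v$, vanishes on $[u_1,c)$, and behaves at infinity as in \eqref{eq:asymp}. The quotient $\rho_1=W_1/\tilde v$ satisfies $\partial_n\rho_1=0$ on $\Gamma$. At the crest, $W_1=O(|\log|\xi||)$ and $\nabla W_1=O(|\xi|^{-1})$. It follows that $\rho_1$ is continuous along $\Lambda$, including at $c$, and tends to $0$ at the initial point $a$. At the endpoint it is comparable to $(u-u_1)^{-1/2}$, by Hopf's lemma in the variable $\zeta'$.

\emph{Step 2: $\rho_1$ is nondecreasing along $\Lambda$.} Define $T$ in $D_+$ by
\[
\dd T=\tilde v^2(\partial_v\rho_1\,\dd u-\partial_u\rho_1\,\dd v).
\]
This form is closed, since $W_1$ and $\tilde v$ are harmonic. The function $T$ is constant along $\Lambda$, and we normalize it to be zero there. On $(a,u_1)$ we have $T_u=-W_1/\xi^2<0$, so $T>0$ there. In the variable $\tilde\omega$, it satisfies $LT=0$ and $T=O(|\tilde\omega|\log|\tilde\omega|)$ at infinity. Since $L|\tilde\omega|^2=0$ in that variable, the maximum principle for $T+\varepsilon|\tilde\omega|^2$ gives $T\ge0$. Thus $\partial_{\mathbf t}\rho_1=-\tilde v^{-2}T_n\ge0$ on $\Gamma$. On $(u_1,c)$ we have $\partial_u\rho_1=-\lim_{v\to0}\tilde v^{-2}T_v\le0$. This proves the claim.

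\emph{Step 3: Green's identity.} Apply Green's identity to $W_1$ and $W_F$ in $D_+$. On $(a,u_1)$ both normal derivatives vanish. There is no contribution from the point $c$, where $W_1$ decays exponentially in $\zeta$, or from $u_1$. There is none from $a$ either, because $W_F=O(|\xi|)$. On $\Lambda$, by \eqref{eq:conjinv},
\[
W_1\partial_nW_F-W_F\partial_nW_1=\rho_1(\tilde v\,\partial_nW_F-W_F\,\partial_n\tilde v)=\rho_1\,\partial_{\mathbf t}\tilde\Xi .
\]
Hence $\int_\Lambda\rho_1\,\dd\tilde\Xi=0$. The function $\tilde\Xi=\Xi/|\xi|^2$ is bounded near $a$ and is $O(u-u_1)$ near $u_1$. We may therefore integrate by parts without boundary terms, and we obtain
\[
\int_\Lambda\tilde\Xi\,\dd\rho_1=0 .
\]
But $\tilde\Xi\ge0$ and $\dd\rho_1\ge0$ on $\Lambda$. On $(u_1,b)$, moreover, $\tilde\Xi$ is positive and $\rho_1$ is not constant. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fold}]
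We return to the strip and put
\[
M=M_1+iM_2=\frac1{\omega_\zeta}\Bigl(\dot\omega-\frac{\omega-b}{b-a}\Bigr),\qquad f_M=M_1f_\varphi+M_2f_\psi .
\]
The function $M$ is real on the bed. It is holomorphic except for a possible simple pole at $0$, with residue $R=\dot b/\omega_{\zeta\zeta}(0)\ge0$. On the surface, $M_2$ is even and vanishes at $\varphi=0$. Elsewhere on the surface, Lemma \ref{lem:V} gives
\[
M_2=\frac1{|\omega_\zeta|}\Bigl(V-\frac{(\omega-b)\cdot n}{b-a}\Bigr)<0 .
\]
The function $w_M$ is harmonic, is bounded at infinity by \eqref{eq:asymp}, and vanishes on the bed away from $0$. Near $0$ it equals $Rw_\psi(0)\im(1/\zeta)+O(|\zeta|)$. Green's identity for $w$ and $w_M$ yields
\begin{equation}\label{eq:green}
	\int_{\psi=1}w\,(\partial_\psi-\beta)w_M\,\dd\varphi=\pi R\,w_\psi(0)^2 .
\end{equation}

Write $w=\rho v$, so that $w_M=\rho v_M+v\rho_M$. We have $v_M=\dot v-v/(b-a)$ and $\beta=v_\psi/v$, and hence $\dot\beta=\partial_\psi(v_M/v)$. On the surface, $\rho_\psi=0$ and $\operatorname{div}(v^2\nabla\rho)=0$. With the Cauchy--Riemann equations for $M$, these give $v^2\partial_\psi\rho_M=-(M_2v^2\rho_\varphi)_\varphi$. Therefore
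\[
w\,(\partial_\psi-\beta)w_M=\dot\beta w^2-\rho\,(M_2v^2\rho_\varphi)_\varphi .
\]
Insert this in \eqref{eq:green} and integrate by parts. The boundary terms vanish at infinity by \eqref{eq:asymp}, and at $\varphi=0$ because $M_2=O(\varphi^2)$. We obtain
\[
\int_{\psi=1}\dot\beta w^2=\pi R\,w_\psi(0)^2-\int_{\psi=1}M_2v^2\rho_\varphi^2>0 .
\]

Finally, differentiate \eqref{eq:lin} in $s$. At the fold, $\dot w$ is bounded and harmonic, with $\dot w_\psi-\beta\dot w=\dot\beta w$ on the surface and $\dot w=-\ddot ru$ on the bed. Green's identity for $w$ and $\dot w$ gives
\[
\int_{\psi=1}\dot\beta w^2=\ddot r\int_{\psi=0}u\,w_\psi .
\]
The last integral is negative by Lemma \ref{lem:signs}. Thus $\ddot r<0$.
\end{proof}

\section{A proof of Theorem \ref{thm:main}}\label{sec:proof}

Part (i) was proved in Proposition \ref{prop:curve}. For (ii), we first show that a fold exists, and then that the speed never returns to its value at the first fold. Part (iii) follows by comparing the two obstacle problems.

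\emph{Existence of a fold.} The Morse index is unbounded as $a\to0$. This is due to Plotnikov \cite{Plotnikov}, and the hodograph gives a short proof. Put $\tau=\log q$, and let $f(\tau)$ be supported in $(\log a,\log b)$, so that it vanishes on the bed. On the right half of the surface, $\beta\,\dd\varphi=\cot\theta\,\dd\tau-\dd\theta$ and $0<\theta<\pi/4$. By conformal invariance of the Dirichlet integral,
\[
\tfrac12Q(f)=\int\bigl(\theta f'^2-2\theta ff'-f^2\cot\theta\bigr)\,\dd\tau\le\int\bigl(3f'^2-\tfrac12f^2\bigr)\,\dd\tau .
\]
Since $b>1/2$, the interval becomes arbitrarily long as $a\to0$, and so $\ind\to\infty$. An eigenvalue must therefore cross zero. By Proposition \ref{prop:curve}, $\dot r$ has a zero.

\emph{The first fold is the global maximum.} Suppose that $r$ is nondecreasing on $(-1,s_0]$. Being analytic and non-constant, it is then strictly increasing there. Any critical point in $(-1,s_0)$ would be a fold with one node by Corollary \ref{cor:count}, and thus a strict local maximum by Proposition \ref{prop:fold}. Hence
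\begin{equation}\label{eq:mono}
r\text{ nondecreasing on }(-1,s_0]\quad\Longrightarrow\quad\dot r>0\text{ on }(-1,s_0).
\end{equation}
As $\dot r$ has a zero, there are $s'<s''$ with $r(s')>r(s'')$. Let $s_*$ be the smallest maximizer of $r$ on $(-1,s'']$. Then $s_*<s''$, and $s_*$ is a fold with one node by Corollary \ref{cor:count}. Thus $\ddot r(s_*)<0$.

Suppose that $r$ returns to the value $r(s_*)$, for the first time at $s^*>s_*$. Corollary \ref{cor:count} gives $N(s_*,s^*)\le1$. Let $s_m$ be a minimizer of $r$ on $[s_*,s^*]$. The function $r$ is piecewise strictly monotone on this interval. By the mountain climbing theorem \cite{Whittaker}, there are continuous paths $s_1(t)\in[s_*,s_m]$ and $s_2(t)\in[s_m,s^*]$ that start at $s_*$ and $s^*$, both end at $s_m$, and satisfy $r(s_1(t))=r(s_2(t))$. The pair $(s_1(t),s_2(t))$ stays in $\mathcal Z$. Therefore $N(s_m,s_m)=N(s_*,s^*)\le1$. Proposition \ref{prop:fold} gives $\ddot r(s_m)<0$, which is impossible at a minimum.

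So $s_*$ is the strict global maximizer of $r$. In particular, it does not depend on the choice of $s'$ and $s''$, and every such choice has $s''>s_*$. Hence $r$ is nondecreasing on $(-1,s_*]$, and \eqref{eq:mono} completes the proof of (ii), with $a_*=-s_*$.

\emph{Extreme waves.} Suppose that an extreme wave $E$ has $r_E>r(s_*)$. The function $h_E(0,\cdot)-h_s(0,\cdot)$ is then negative at $0$ and positive at $1$ for every $s$. By Lemma \ref{lem:nodal} and the argument for Corollary \ref{cor:count}, it has exactly one zero $\psi_0$.

Lemma \ref{lem:U} holds for $E$, with $a=0$. For either wave, the convexity of $h(0,\cdot)$ gives
\begin{equation}\label{eq:legendre}
U'(u)=1+\tfrac12u^3+\min_{0\le\psi\le1}\bigl(u\,h(0,\psi)-\psi\bigr),\qquad a\le u\le c .
\end{equation}
Let $u_E<u_s$ be the speeds of the two flows at $(x,\psi)=(0,\psi_0)$. Comparing the minimizers in \eqref{eq:legendre} with $\psi_0$, we see that $U_E'-U_s'$ is nonnegative for $u\le u_E$, nonpositive for $u\ge u_s$, and decreasing in between. Since $U_E-U_s$ is positive at both ends of $[a,c_s]$, where $a=-s$, it is positive throughout that interval.

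Extended by zero, $U_E$ is locally $C^{1,1}$ in $\{v>0\}$ and satisfies $LU_E\le q^2$. The maximum principle gives $U_E\ge U_s>0$ in $D_+(s)$, so $D_+(s)\subset D_+(E)$. Thus the surface angles satisfy $\theta_s\le\theta_E$ at equal values of $q$. On either surface, $h=-q^2/2$ and $\dd x=q\cot\theta\,\dd q$. Integration gives
\[
h_E(x+x_a,1)\le h_s(x,1)\qquad(x\ge0),
\]
where $x_a>0$ is the position at which $E$ has surface speed $a$.

Now let $a\to0$, so that $x_a\to0$. Then $h_E\le h_s+o(1)$ uniformly on the surface. By the maximum principle, the same holds in the whole strip. From \eqref{eq:legendre} we get $U_E'\le U_s'+o(1)$ on $[a,c_s]$, and hence $U_E(c_s)\le U_E(a)+o(1)\to0$. But $c_s$ stays in $[1,c_{s_*}]$, a compact subset of $(0,c_E)$, on which $U_E>0$. This contradiction proves (iii). The final assertion of the theorem follows from the intermediate value theorem. \qed

\section{Instability beyond the fastest wave}\label{sec:unstable}

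We now prove Theorem \ref{thm:unstable}, beginning with the Morse index.

\begin{lemma}\label{lem:index}
We have $\ind\ge2$ for all $s>s_*$.
\end{lemma}

\begin{proof}
The even function $|v|$ has $Q(|v|)=0$ and is not smooth. It cannot be a minimizer, so $\ind\ge1$ for every wave. At a fold with one node, the simple zero eigenvalue has derivative $-\int\dot\beta w^2/\int w^2$, which is negative by Proposition \ref{prop:fold}. So the index increases by one there. In particular, $\ind\ge2$ just after $s_*$.

Suppose that $s_0>s_*$ is the smallest parameter at which $\ind=1$. Then $s_0$ is a fold. If $N(s_0,s_0)\ge2$, then $w$ has alternating signs on three consecutive intervals of the crest line. These lie in three different components of $\{w\ne0\}$ in the half-strip. Otherwise a path joining the outer two, together with its mirror image, would enclose the middle one, contrary to the maximum principle. The even extensions of the restrictions of $w$ to these components span a three-dimensional space on which $Q=0$. This is impossible, since $Q$ is positive definite on a subspace of even functions of codimension two. Hence $s_0$ is a fold with one node. But then $\ind=1$ just before $s_0$, a contradiction.
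\end{proof}

It remains to convert this into a growing mode. We use a count of the type due to Grillakis \cite{Grillakis}. Reflection in the crest makes the problem symmetric, as in \cite{LY}, and an exponential weight makes it Fredholm.

Let $\Phi$ be the perturbation of the velocity potential on the steady surface. Here $w$ denotes $q$ times the normal displacement of the surface. For perturbations proportional to $e^{\sigma t}$, the linearized kinematic and dynamic conditions are
\begin{equation}\label{eq:dyn}
\cD w=\cG\Phi,\qquad \cD\Phi=-\beta w,\qquad \cD=\sigma q^{-2}+\partial_\varphi,
\end{equation}
where $\cG$ is the Fourier multiplier $k\tanh k$; compare \cite{Lin,LY}.

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
Fix $s>s_*$ and a small $\varepsilon\in(0,\kappa)$. On the spaces $X^j=e^{\varepsilon\varphi}H^j(\R)$, both $\cG$ and $\cD$ are invertible operators of order one, for all $\sigma\ge0$. For $0\le\mu\le1$ put
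\[
T(\sigma,\mu)=-\cD\cG^{-1}\cD-\mu\beta\colon X^1\to X^0 .
\]
Then $T(0,\mu)=\cA-\mu\beta$, and $T(\sigma,0)$ is invertible. We have $\|\cD^{-1}\|\le c^2/\sigma$ and $\|\partial_\varphi\cD^{-1}\|\le C$ on $X^0$. Hence $\cD^{-1}\cG\cD^{-1}\beta$ is small for large $\sigma$, and $T(\sigma,\mu)$ is then invertible for all $\mu$.

The operator $T$ is a compact perturbation of its limit at infinity. The symbol of that limit, evaluated at $k-i\varepsilon$, can vanish only if
\[
\sigma c^{-2}+\varepsilon+ik=\pm i\sqrt\mu\,c^{-3/2}\,\Omega(k-i\varepsilon),\qquad \Omega(k)=k\sqrt{\tanh k/k}.
\]
On $\R$, the function $\Omega$ is real and $|\Omega'|\le1$, and $\Omega''$ is bounded in a strip around $\R$. Since $c>1$, for small $\varepsilon$ the real part of the right-hand side is less than $\varepsilon$. So the symbol does not vanish, and $T$ is Fredholm. The same argument applies with $\varepsilon$ replaced by any $\varepsilon'\in[0,\varepsilon]$ with $\sigma+\varepsilon'>0$. For $\sigma=\varepsilon'=0$, the symbol $k\coth k-\mu c^{-3}$ is positive. The coefficients converge exponentially, so we may shift the contour in the Fourier transform. This shows that the kernel of $T(0,\mu)$ lies in every $H^j$. It also shows that, for $\sigma>0$, every solution of \eqref{eq:dyn} in $X^1\times X^1$ lies in every $H^j\times H^j$. It therefore suffices to find $\sigma>0$ for which $T(\sigma,1)$ has a kernel. Suppose that there is none.

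Let $Jf(\varphi)=f(-\varphi)$. Since $q$ and $\beta$ are even, the operators
\[
B(\sigma,\mu)=Je^{-\varepsilon\varphi}T(\sigma,\mu)e^{\varepsilon\varphi}
\]
form a continuous family of self-adjoint Fredholm operators on $L^2$ with domain $H^1$. We use their spectral flow \cite{BLP}. Consider the path from $(0,0)$ to $(0,\mu_0)$ and then straight to $(\sigma_0,1)$, where $1-\mu_0$ and $\sigma_0$ are small and positive. This path can be closed up through invertible operators, along $\mu=1$, a line on which $\sigma$ is large, and $\mu=0$. Its spectral flow is therefore zero.

On the other hand, at $\sigma=0$ the crossing form with respect to $\mu$ is
\[
-\int\beta f(\varphi)f(-\varphi)\,\dd\varphi,\qquad f\in\ker(\cA-\mu\beta).
\]
It is negative on even functions and positive on odd ones. By \eqref{eq:odd}, there is no odd kernel for $\mu<1$. Since $\beta>0$, the even kernels for $\mu<1$ have total dimension $\ind$. So the first leg contributes $-\ind$.

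On the second leg, only the eigenvalues that vanish at $(0,1)$ can change sign. Exactly one of them is negative at $(0,\mu_0)$, namely the one belonging to the odd function $v$. So the second leg contributes at most $1$. Altogether $0\le1-\ind$, which contradicts Lemma \ref{lem:index}.
\end{proof}

\end{document}
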